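\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amstext,amsfonts,amsthm,amssymb,bbm,hyperref}

\def\Sp{\operatorname{Sp}}
\def\SL{\operatorname{SL}}
\def\SO{\operatorname{SO}}
\def\dist{\operatorname{dist}}
\def\mes{\operatorname{mes}}
\def\supp{\operatorname{supp}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\F{\mathcal F}
\def\T{\intercal}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defin}{Definition}[section]
\newtheorem{assum}[defin]{Assumption}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cl}[defin]{Claim}
\newtheorem{rmk}[defin]{Remark}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}

\begin{document}

\title{A parametric Furstenberg theorem in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe a single realisation of a product of independent random matrices in $\SL(d,\R)$ or $\Sp(2W,\R)$, depending analytically on $k$ real parameters, at all values of the parameters at once. We assume Zariski density, but neither monotonicity in the parameters nor regularity of the distribution. The main result is that at most $k$ of the products of the leading singular values can deviate, at the same time, from the values prescribed by the Lyapunov exponents. For $k=1$ we also determine all the limiting growth rates at a Baire-generic parameter. In particular, the transfer matrices of the Anderson model on a strip of width $W\geq2$ almost surely grow exponentially at every energy, with rate at least $(\gamma_1+\gamma_2)/2$, and this bound is attained. The results answer the questions of Goldsheid and Sodin on uniform convergence to the Lyapunov exponents, and contain as a special case their conjectured lower bound on eigenfunctions.
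\end{abstract}

\section{Introduction}

Let $G$ be either $\SL(d,\R)$ or $\Sp(2W,\R)$ (in which case $d=2W$), and let $r$ be its rank, $r=d-1$ or $r=W$. Let $I\subset\R^k$ be a compact box, and let $g_n$, $n\in\Z$, be independent, identically distributed random functions from $I$ to $G$. The following is assumed throughout.

\begin{assum}\label{assum}
(a) The $g_n$ extend to holomorphic matrix-valued functions on a fixed complex neighbourhood $\mathcal U$ of $I$, and $\E\sup_{\mathcal U}\|g_1\|^\kappa<\infty$ for some $\kappa>0$; (b) for each $t\in I$, the support of $g_1(t)$ generates a Zariski-dense subgroup of $G$.
\end{assum}

\noindent The distribution may well be supported on two points. For an interval of integers $\Lambda=(a,b]$, set
\[ \Phi_\Lambda(t)=g_b(t)\cdots g_{a+1}(t)~,\qquad \Phi_n(t)=\Phi_{(0,n]}(t)~. \]

The motivating example comes from the operator $H$ on $\ell_2(\Z_+\to\C^W)$,
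\begin{equation}\label{eq:H}
(H\psi)(n)=\psi(n+1)+V(n)\psi(n)+\psi(n-1)~,\qquad \psi(-1)=0~.
\end{equation}
Here $V(n)$ are independent, identically distributed real symmetric matrices with $\E\|V(n)\|^\kappa<\infty$, whose support has no non-trivial invariant subspace and contains two matrices with difference of rank one. The parameter is the energy $\lambda$, and
\[ g_{n+1}(\lambda)=\begin{pmatrix}\lambda-V(n)&-\mathbbm1\\ \mathbbm1&0\end{pmatrix}~. \]
Part (b) of the assumption holds for all $\lambda$ by \cite{GM,G95}. In the Anderson model, $V(n)=\Delta_W+\operatorname{diag}(v_{n,1},\cdots,v_{n,W})$, where $\Delta_W$ is the adjacency matrix of the path with $W$ vertices, and the $v_{n,i}$ are independent copies of a non-constant random variable $v$.

Denote by $s_1\geq\cdots\geq s_d$ the singular values of a matrix. For fixed $t$, the sequence $\frac1n\log s_j(\Phi_n(t))$ converges almost surely to the Lyapunov exponent $\gamma_j(t)$, by Furstenberg and Kesten \cite{FK}. The exponents are distinct, by Guivarc'h and Raugi \cite{GR} and Goldsheid and Margulis \cite{GM}. However, the exceptional event depends on $t$, while the parameters of interest, such as the eigenvalues of $H$, depend on the realisation. One is thus led to ask how a typical realisation behaves for all $t$ simultaneously.

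For $2\times2$ matrices this is well understood. Goldsheid \cite{G80} found that convergence fails on a dense subset of the spectrum. Gorodetski and Kleptsyn \cite{GorKl} proved, for monotone $C^1$ one-parameter families in $\SL(2,\R)$ which are nowhere uniformly hyperbolic, that the upper limit of $\frac1n\log\|\Phi_n(t)\|$ equals $\gamma_1(t)$ for all $t$, whereas the lower limit vanishes on a residual set. Their proof uses the order on the projective line. Holomorphic families were studied from a different point of view, that of bifurcation currents, by Deroin and Dujardin \cite{DD} and, in higher rank, by Martin-Baillon \cite{MB}.

For larger matrices much less is available. The upper bound of Craig and Simon \cite{CS}, applied to exterior powers, holds for all parameters. For the strip, Goldsheid and Sodin \cite{GS} showed that at each energy all the Lyapunov exponents are attained along a subsequence, and Macera and Sodin \cite{MS} showed that two distant boxes are not resonant at the same energy. In \cite[Section 5]{GS} it is asked whether, almost surely, for all $\lambda$ in the spectrum
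\begin{equation}\label{eq:Q}
\lim_{n\to\infty}\frac1n\log s_j(\Phi_n(\lambda))=\gamma_j(\lambda)\quad(j<W)~,\qquad
\limsup_{n\to\infty}\frac1n\log s_j(\Phi_n(\lambda))\leq\gamma_j(\lambda)\quad(j\leq W)~,
\end{equation}
and it is suggested that $\liminf\frac1n\log s_W(\Phi_n(\lambda))$ vanishes on a dense set of energies. The reason for these questions is that the first property in (\ref{eq:Q}) would determine the exact rate of decay of the eigenfunctions.

\medskip
To state our results we need some notation. Let $\F$ be the manifold of flags $\xi=(\xi_1\subset\cdots\subset\xi_r)$ in $\R^d$, where $\dim\xi_j=j$, and the $\xi_j$ are isotropic in the symplectic case. We identify $\xi_j$ with a unit vector in $\bigwedge^j\R^d$, defined up to sign. Set
\[ L_j(g)=\log\|g^{\wedge j}\|~,\quad L_j(g,\xi)=\log\|g^{\wedge j}\xi_j\|~,\quad \Gamma_j=\gamma_1+\cdots+\gamma_j~,\quad \alpha_j=\gamma_j-\gamma_{j+1}>0~. \]
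Fix a flag $\xi$, and define the defects
\[ D_j(\Lambda,t)=|\Lambda|\,\Gamma_j(t)-L_j(\Phi_\Lambda(t),\xi)~,\qquad \delta_j(n,t)=\Gamma_j(t)-\frac1nL_j(\Phi_n(t))~. \]
Thus $\frac1n\log s_j(\Phi_n(t))=\gamma_j(t)-\delta_j(n,t)+\delta_{j-1}(n,t)$, with $\delta_0=0$. The main theorem says that $k$ parameters can produce at most $k$ defects.

\begin{thm}\label{thm:1}
For any $\epsilon>0$ there exist $C,c>0$ such that the following holds with probability at least $1-Ce^{-cn}$. For every $t\in I$ and any disjoint intervals $\Lambda_1,\Lambda_2,\cdots\subset(0,n]$,
\[ \#\big\{(i,j)\,:\,1\leq j\leq r~,\ |D_j(\Lambda_i,t)|\geq\epsilon n\big\}\leq k~. \]
\end{thm}

\begin{cor}\label{cor:1}
Almost surely, the following holds as $n\to\infty$, with errors uniform in $t\in I$.
\begin{enumerate}
\item[(a)] $\delta_j(n,t)\geq-o(1)$ for all $j$, and all but at most $k$ of the numbers $\delta_1(n,t),\cdots,\delta_r(n,t)$ are $o(1)$.
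\item[(b)] If $k<r$, then $\frac1n\log\|\Phi_n(t)\|\geq\frac{1}{k+1}\Gamma_{k+1}(t)-o(1)$. In particular, the product grows exponentially for every $t$.
\item[(c)] If $k=1$, then $\delta_j(n,t)\leq\frac12\alpha_j(t)+o(1)$ and, with the convention $\gamma_0=\gamma_1$,
\begin{equation}\label{eq:half}
\frac{\gamma_j(t)+\gamma_{j+1}(t)}2-o(1)\leq\frac1n\log s_j(\Phi_n(t))\leq\frac{\gamma_{j-1}(t)+\gamma_j(t)}2+o(1)\qquad(1\leq j\leq r)~.
\end{equation}
\end{enumerate}
\end{cor}

The first item has a geometric meaning. Consider the convex hull of the orbit of the Lyapunov vector under the Weyl group (for $\SL(d,\R)$, a permutohedron). The Furstenberg--Kesten theorem places the vector $(\frac1n\log s_j(\Phi_n(t)))_j$ near a vertex of this polytope, for one $t$. The Craig--Simon bound places it near the polytope, for all $t$. Corollary~\ref{cor:1} places it near the $k$-dimensional skeleton, for all $t$.

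For one parameter, we show that there is a dichotomy: locally in $t$, the $j$-th defect either tends to zero uniformly, or reaches the largest value allowed by Corollary~\ref{cor:1}, at which $s_j$ and $s_{j+1}$ collide on the exponential scale. Denote by $e_j$ the standard basis vectors.

\begin{thm}\label{thm:2}
Let $k=1$. There exist deterministic closed sets $\Sigma_1,\cdots,\Sigma_r\subset I$ such that, almost surely:
\begin{enumerate}
\item[(a)] $\delta_j(n,\cdot)\to0$ uniformly on compact subsets of $I\setminus\Sigma_j$;
\item[(b)] $\limsup_{n\to\infty}\sup_{t\in U}\big(\delta_j(n,t)-\frac12\alpha_j(t)\big)=0$ for each open $U\subset I$ which meets $\Sigma_j$;
\item[(c)] for all $t$ in a residual subset of $I$, the set of limit points of $(\delta_1(n,t),\cdots,\delta_r(n,t))$ is equal to
\[ \{0\}\cup\bigcup_{j\,:\,t\in\Sigma_j}\big[0,\tfrac12\alpha_j(t)\big]\,e_j~. \]
\end{enumerate}
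\end{thm}

For the operator (\ref{eq:H}) we exhaust $\R$ by intervals $I$, and regard the $\Sigma_j$ as subsets of $\R$. Let $\sigma$ be the almost sure spectrum of the corresponding operator on $\Z$, which is also the essential spectrum of $H$.

\begin{thm}\label{thm:3}
(a) For the operator (\ref{eq:H}), $\Sigma_W=\sigma$. (b) For the Anderson model, each of the sets $\Sigma_1,\cdots,\Sigma_W$ contains the open set
\[ \mathcal O=\Big\{\lambda\,:\,\dist(\lambda,\supp v)<2-2\cos\frac{\pi}{W+1}\Big\}~. \]
\end{thm}

Hence, in any Anderson model on a strip, both bounds in (\ref{eq:half}) are attained along subsequences, for all $j$, on a residual subset of $\mathcal O$. The first property in (\ref{eq:Q}) therefore fails for every $1\leq j<W$, and the second one for every $2\leq j\leq W$; the inequalities (\ref{eq:half}) are their sharp replacement. Also, $\liminf\frac1n\log s_W(\Phi_n(\lambda))=0$ on a residual subset of the interior of $\sigma$, as suggested in \cite{GS}.

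Although (\ref{eq:Q}) is false, Theorem~\ref{thm:1} serves the purpose for which it was proposed, and allows the operator to depend on additional parameters.

\begin{cor}\label{cor:2}
Let the potential in (\ref{eq:H}) depend on $u\in\R^p$, $0\leq p<W$, so that Assumption~\ref{assum} holds for $t=(\lambda,u)\in I$. Almost surely, for all $(\lambda,u)\in I$, each non-zero formal solution of $H\psi=\lambda\psi$ satisfies
\[ \liminf_{n\to\infty}\frac1n\log(\|\psi(n)\|+\|\psi(n+1)\|)\geq-\gamma_{W-p}(\lambda,u)~. \]
\end{cor}

\noindent The case $p=0$ is the bound conjectured in \cite{GS} (see also \cite[Remark 1.1]{MS}); it matches the upper bound on eigenfunctions from \cite{KLS,MS}. For $p=1$ one may take as $u$ the coupling constant of the Anderson model, and obtain a bound valid for all non-zero couplings at once.

\medskip
Here is the idea behind Theorem~\ref{thm:1}. The $j$-th defect grows when the flag carried by the product lies close to a Schubert divisor determined by the next block of matrices. The intersection of $q$ different divisors has codimension $q$, so a $k$-parameter family of flags misses a generic translate of it when $q>k$, as in Kleiman's transversality theorem \cite{Kl}. There are two obstacles to making this into a proof. First, the next block also depends on $t$. We argue by induction on the dimension of the parameter set: the defects that are already present confine $t$ to polynomially many exponentially small cells, and on each cell a short block is essentially constant. The use of semialgebraic sets to eliminate parameters is borrowed from the work of Bourgain \cite{B}; in one dimension it appears in \cite{GS,MS} as counting the endpoints of intervals. Second, the random flag is not generic in the sense of Lebesgue measure, since its distribution may have small dimension. We prove (Proposition~\ref{p:trans}) that semialgebraic sets of polynomial degree do not detect the difference. For sets of bounded degree, this goes back to the regularity theorem of Guivarc'h \cite{Gu}.

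Section~\ref{s:prelim} contains the standard tools, and Section~\ref{s:trans} contains the estimate just mentioned. Theorem~\ref{thm:1} and the two corollaries are proved in Section~\ref{s:1}, and Theorems~\ref{thm:2} and \ref{thm:3} in Sections~\ref{s:2} and \ref{s:3}.

\medskip
Two remarks are in order. First, the number $k$ in Theorem~\ref{thm:1} can not be lowered. Take a Zariski-dense random walk on $\SL(d,\R)$, $d>k$, and conjugate it by the unipotent matrix $h(t)$ with $h(t)e_j=e_j+t_je_{j+1}$ for $j\leq k$ and $h(t)e_j=e_j$ for $j>k$. If $I$ is large, then with positive probability there is $t\in I$ for which $h(t)e_1,\cdots,h(t)e_k$ lie in the Oseledets hyperplane, and then $D_1,\cdots,D_k$ (for the standard flag) all grow linearly. Second, some questions remain open. For $k\geq2$ we do not determine which part of the skeleton is attained, and for $j<W$ we do not describe $\Sigma_j$ outside $\mathcal O$. Also, unlike \cite{GorKl}, we need analytic dependence on the parameters.

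\section{Preliminaries}\label{s:prelim}

We call an event \emph{rare} if its probability is at most $Ce^{-cn}$, where $C,c>0$ may depend on the family $g_n$ and on the numerical parameters ($\epsilon,\theta,A,\cdots$) that have been fixed, but not on $n$, on points of $I$, or on the vectors, flags, intervals and sets involved. A union of polynomially many rare events is rare. We always assume that $n$ is large and that the probability space is complete. If an estimate holds with error $\epsilon n$ outside a rare event for every $\epsilon>0$, then by the Borel--Cantelli lemma it almost surely holds with error $o(n)$.

We embed $\F$ in a Euclidean space by $\eta\mapsto(\eta_j\otimes\eta_j)_{j\leq r}$. It is a connected compact real algebraic manifold, on which $G_c=G\cap\SO(d)$ acts transitively by isometries. Let $N=\dim\F$, and let $\mes$ be the invariant probability measure.

\paragraph{Elementary bounds} There is $K\geq1$ such that $|\Gamma_j|\leq K$ and, for any $\epsilon>0$, outside a rare event we have for all $\Lambda\subset(0,n]$
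\begin{equation}\label{eq:elem}
\sup_{\mathcal U}\|\Phi_\Lambda\|~,\quad \sup_{t,\zeta}e^{|L_j(\Phi_\Lambda(t),\zeta)|}~,\quad \operatorname{Lip}\big[(t,\zeta)\mapsto L_j(\Phi_\Lambda(t)^{\pm1},\zeta)\big]\ \leq\ e^{K|\Lambda|+\epsilon n}~,
\end{equation}
where $(t,\zeta)$ runs over $I\times\F$. Indeed, all these quantities are at most $C\prod_{m\in\Lambda}\sup_{\mathcal U}\|g_m\|^C$, and one applies the Chebyshev inequality. If $|\Lambda|\geq cn$, we may write $e^{2K|\Lambda|}$ on the right-hand side.

\paragraph{Large deviations} The next lemma is a form of the estimate of Le Page (see \cite[Chapter V]{BL}). We include a short proof, to make the uniformity in $t$ explicit.

\begin{lemma}\label{l:ld}
Let $\rho$ be an irreducible representation of $G$ in a Euclidean space, and let $\gamma_\rho(t)$ be the top Lyapunov exponent of $\rho(\Phi_n(t))$. Then $\gamma_\rho$ is continuous. For $\epsilon>0$, $\Lambda\subset(0,n]$, $t\in I$ and a unit vector $w$, the events
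\[ \big\{\log\|\rho(\Phi_\Lambda(t))w\|\leq|\Lambda|\gamma_\rho(t)-\epsilon n\big\}~,\qquad\big\{\exists t'\in I\,:\,\log\|\rho(\Phi_\Lambda(t'))\|\geq|\Lambda|\gamma_\rho(t')+\epsilon n\big\} \]
are rare. The same is true for the transposed products.
\end{lemma}

\begin{proof}
Fix $t_0$, and let $\gamma=\gamma_\rho(t_0)$. By Zariski density the action is strongly irreducible, hence $\frac1\ell\E\log\|\rho(\Phi_\ell(t_0))w\|\to\gamma$ uniformly in unit $w$ \cite[Corollary III.3.4]{BL}. By dominated convergence, there are $\ell$ and a neighbourhood $U$ of $t_0$ such that
\[ \inf_{t\in U,\,\|w\|=1}\E\log\|\rho(\Phi_\ell(t))w\|\geq\ell(\gamma-\epsilon)~,\qquad\E\sup_{t\in U}\log\|\rho(\Phi_\ell(t))\|\leq\ell(\gamma+\epsilon)~. \]
In particular, $|\gamma_\rho-\gamma|\leq\epsilon$ on $U$. The random variables above are dominated by one with an exponential moment. Thus for small $s>0$ and all $t\in U$, $\|w\|=1$,
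\[ \E\,\|\rho(\Phi_\ell(t))w\|^{-s}\leq e^{-s\ell(\gamma-2\epsilon)}~,\qquad\E\sup_U\|\rho(\Phi_\ell)\|^s\leq e^{s\ell(\gamma+2\epsilon)}~. \]
Multiplying these bounds over consecutive blocks of $\Lambda$ and using the Chebyshev inequality, we get the assertion on $U$ with $4\epsilon$ in place of $\epsilon$. Finally, $I$ is compact, and the matrices $g_n^\T$ also satisfy Assumption~\ref{assum} and have the same exponents.
\end{proof}

Apply the lemma to the span of the vectors $\zeta_j$, $\zeta\in\F$, which is an irreducible representation with top exponent $\Gamma_j$. We see that for fixed $t$ and $\zeta$ the numbers $L_j(\Phi_\Lambda(t),\zeta)$, $L_j(\Phi_\Lambda(t)^\T,\zeta)$ and $L_j(\Phi_\Lambda(t))$ are within $\epsilon n$ of $|\Lambda|\Gamma_j(t)$, outside a rare event. Also, outside a rare event,
\begin{equation}\label{eq:upper}
L_j(\Phi_\Lambda(t))\leq|\Lambda|\Gamma_j(t)+\epsilon n\qquad\text{for all $t\in I$, $\Lambda\subset(0,n]$, $0\leq j\leq d$}
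\end{equation}
(in the symplectic case $L_{d-j}=L_j$). Since $\log s_2(g^{\wedge j})=L_{j-1}(g)+L_{j+1}(g)-L_j(g)$, the bound (\ref{eq:upper}) implies that
\begin{equation}\label{eq:gap}
L_j(\Phi_\Lambda(t))\geq|\Lambda|\Gamma_j(t)-b\ \Longrightarrow\ \log s_2(\Phi_\Lambda(t)^{\wedge j})\leq|\Lambda|(\Gamma_j(t)-\alpha_j(t))+b+2\epsilon n~.
\end{equation}
Let $\alpha_*=\frac12\min_{j,t}\alpha_j(t)>0$. For a matrix $Y$ and unit vectors $w,w'$, the sine of the angle between $Yw$ and $Yw'$ is at most $s_1(Y)s_2(Y)/(\|Yw\|\|Yw'\|)$. Hence, for fixed $t,\zeta,\zeta'$ and $|\Lambda|\geq cn$, outside a rare event
\begin{equation}\label{eq:contr}
\dist(\Phi_\Lambda(t)\zeta,\Phi_\Lambda(t)\zeta')\leq e^{-\alpha_*|\Lambda|}~,
\end{equation}
and similarly for the transposed product.

\paragraph{A three-term inequality} The following is the elementary step in the avalanche principle of Goldstein and Schlag \cite{GSch}. For rectangular matrices $X,Y,Z$ with $Y\neq0$,
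\begin{equation}\label{eq:three}
\left|\,\|XYZ\|-\frac{\|XY\|\,\|YZ\|}{\|Y\|}\,\right|\leq3\,\|X\|\,\|Z\|\,s_2(Y)~.
\end{equation}
Indeed, the left-hand side vanishes when $Y$ has rank one. Replacing $Y$ with its best rank-one approximation preserves $\|Y\|$, and changes the two terms by at most $\|X\|\|Z\|s_2(Y)$ and $2\|X\|\|Z\|s_2(Y)$, respectively.

\paragraph{Semialgebraic sets} A set has degree at most $M\geq2$ if it is a Boolean combination of sign conditions on at most $M$ polynomials of degree at most $M$. All our sets lie in spaces of bounded dimension. We use the following facts (see \cite[Chapter 14]{BPR}, \cite[Chapter 9]{B}). A set defined from sets of degree $\leq M$ by a first-order formula of bounded length (for example, a projection or a boundary) has degree $\leq M^C$. A set of degree $\leq M$ has at most $M^C$ connected components; if its dimension is less than that of the ambient space, it lies in the zero set of a non-zero polynomial of degree $\leq M^C$. The boundary in $\F$ of a semialgebraic set has dimension $<N$.

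In particular, if $X\subset I$ has degree $\leq n^A$ and all its coordinate projections have length $\leq h$, then $X$ meets polynomially many cells of the grid of mesh $h$. We mark a deterministic point of $I$ in each cell that meets $I$.

\begin{lemma}\label{l:approx}
For any $\epsilon>0$ there is $A$ with the following property. For $\Lambda\subset(0,n]$, outside a rare event there exist functions $\widetilde D_j(\Lambda,\cdot)$ on $I$ and a map $\widetilde\zeta_\Lambda:I\to\F$ such that
\[ |\widetilde D_j(\Lambda,t)-D_j(\Lambda,t)|\leq\epsilon n~,\qquad\dist(\widetilde\zeta_\Lambda(t),\Phi_\Lambda(t)\xi)\leq e^{-n}\qquad(t\in I)~, \]
and the graph of $\widetilde\zeta_\Lambda$ and the sub- and superlevel sets of $\widetilde D_j(\Lambda,\cdot)$ have degree $\leq n^A$. These objects and the rare event are determined by $(g_m)_{m\in\Lambda}$.
\end{lemma}

\begin{proof}
Assume (\ref{eq:elem}) for this $\Lambda$, with right-hand side $e^{2Kn}$. For any $K'$, truncating the Chebyshev expansion of $\Phi_\Lambda$ gives a matrix polynomial $\widetilde\Phi$ of degree $\leq C(K')n$ which is within $e^{-K'n}$ of $\Phi_\Lambda$ on $I$. Take $K'$ large, and choose polynomials $p_j>0$ with $|\log p_j-\Gamma_j|\leq\epsilon/2$ on $I$. Set $\widetilde D_j=|\Lambda|\log p_j-\log\|\widetilde\Phi^{\wedge j}\xi_j\|$. Let $\widetilde\zeta_\Lambda(t)$ be the lexicographically first point of $\F$ nearest to the tuple of orthogonal projections onto the lines spanned by $\widetilde\Phi(t)^{\wedge j}\xi_j$.
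\end{proof}

\noindent On the exceptional event, all sets defined using $\widetilde D_j$ or $\widetilde\zeta_\Lambda$ are understood to be empty.

\paragraph{Schubert varieties} For $\zeta\in\F$ and a non-empty $J\subset\{1,\cdots,r\}$, let
\[ Z_J(\zeta)=\{\eta\in\F\,:\,\langle\eta_j,\zeta_j\rangle=0\ \text{ for all }j\in J\}~. \]

\begin{lemma}\label{l:schub}
We have $\dim Z_J(\zeta)\leq N-|J|$ and $\dist(\eta,Z_J(\zeta))\leq C\max_{j\in J}|\langle\eta_j,\zeta_j\rangle|^c$, where $C,c>0$ depend only on $G$.
\end{lemma}

\begin{proof}
By $G_c$-invariance, we may take for $\zeta$ the standard flag. Let $B$ be its stabiliser. The Bruhat cells $B^\T w\zeta$, with $w$ in the Weyl group, partition $\F$, and the codimension of a cell is the length of $w$. The pairing $\langle\eta_j,\zeta_j\rangle$ is non-zero on the cell if $w\zeta_j=\pm\zeta_j$, that is, if the $j$-th simple reflection does not occur in a reduced word for $w$; otherwise it vanishes identically on the cell. So $Z_J(\zeta)$ is a non-empty union of cells of codimension $\geq|J|$. The second assertion is the {\L}ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} for the polynomial $\sum_{j\in J}\langle\eta_j,\zeta_j\rangle^2$ on $\F$.
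\end{proof}

\section{Random flags and semialgebraic sets}\label{s:trans}

\begin{prop}\label{p:trans}
Fix $A,\epsilon>0$. Let $t\in I$, and let $\eta=\Phi_n(t)\xi$ or $\eta=\Phi_n(t)^\T\xi$. Let $E\subset\F$ be a semialgebraic set of degree $\leq n^A$. Then:
\begin{enumerate}
\item[(a)] the event $\{\dist(\eta,\partial E)\leq e^{-\epsilon n}\}$ is rare;
\item[(b)] if $\mes E\leq e^{-\epsilon n}$, then the event $\{\dist(\eta,E)\leq e^{-\epsilon n}\}$ is rare.
\end{enumerate}
\end{prop}

If $\mes E\leq e^{-\epsilon n}$, each point of $E$ is within $Ce^{-\epsilon n/N}$ of $\partial E$, so (b) follows from (a). We prove (a) for $\eta=\Phi_n(t)\xi$, the transposed case being the same, and omit $t$ from the notation.

We start with polynomials of bounded degree (cf.\ \cite{Gu} and \cite[Chapter 14]{BQ}). Fix $q\geq1$. For $\zeta\in\F$, let $w(\zeta)=(\zeta_1\otimes\cdots\otimes\zeta_r)^{\otimes2q}$, and let $\mathcal V$ be the span of these unit vectors. The representation $\rho$ of $G$ in $\mathcal V$ is generated by a highest weight vector, and is therefore irreducible. We have $\rho(g)^\T=\rho(g^\T)$ and
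\begin{equation}\label{eq:rho}
\log\|\rho(g)w(\zeta)\|=2q\sum_{j\leq r}L_j(g,\zeta)~,\quad\log\|\rho(g)\|=2q\sum_{j\leq r}L_j(g)~,\quad\frac{s_2(\rho(g))}{s_1(\rho(g))}\leq\max_{j\leq r}\frac{s_{j+1}(g)}{s_j(g)}~.
\end{equation}
A complex polynomial of degree $\leq q$ in the ambient coordinates can be homogenised on $\F$ using the relations $\|\zeta_j\|^2=1$. Thus it has the form $\langle\phi,w(\zeta)\rangle$ with $\phi\in\mathcal V\otimes\C$.

\begin{cl}\label{cl:bounded}
For fixed $q$ and $\epsilon$, and any $\phi\in\mathcal V\otimes\C$, the event $\{|\langle\phi,w(\Phi_n\xi)\rangle|<e^{-\epsilon n}\|\phi\|\}$ is rare.
\end{cl}

\begin{proof}
We may assume that $\phi$ is a real unit vector. Let $Y=\rho(\Phi_n)$. By (\ref{eq:three}),
\[ |\langle\phi,w(\Phi_n\xi)\rangle|\geq\frac{|\langle\phi,Yw(\xi)\rangle|}{\|Y\|}\geq\frac{\|Y^\T\phi\|}{\|Y\|}\cdot\frac{\|Yw(\xi)\|}{\|Y\|}-3\,\frac{s_2(Y)}{\|Y\|}~. \]
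By Lemma~\ref{l:ld} and (\ref{eq:rho}), outside a rare event the first term is at least $e^{-\epsilon'n}$, for any fixed $\epsilon'>0$, and the second one is at most $3e^{-\alpha_*n}$.
\end{proof}

Cover $\F$ by finitely many compact sets $\F'$, such that in a neighbourhood of each of them some $N$ of the ambient coordinates, $x_1,\cdots,x_N$, form a chart. Note that $|x_i|\leq1$. The image of $\partial E$ under $(x_1,\cdots,x_N)$ lies in the zero set of a non-zero polynomial of degree $\leq n^{A'}$. So the proposition follows from the case $i=N$ of the next claim.

\begin{cl}\label{cl:ind}
Fix $0\leq i\leq N$ and $A,\epsilon>0$. Let $p\in\C[z_1,\cdots,z_i]$ be a non-zero polynomial of degree $\leq n^A$. Then the following event is rare: $\eta\in\F'$, and $(x_1(\eta),\cdots,x_i(\eta))$ is within $e^{-\epsilon n}$ of a complex zero of $p$.
\end{cl}

\begin{proof}
We use induction on $i$; for $i=0$ there are no zeros. Write $z'=(z_1,\cdots,z_{i-1})$ and $x'=(x_1,\cdots,x_{i-1})$. We may assume that $p$ is square-free and depends on $z_i$. Choose $b_1\in[0,1]$ and $b_2\in[2,3]$ so that $p(\cdot,b_1)$ and $p(\cdot,b_2)$ are non-zero. Let $\widetilde p(z')$ be the product of these two polynomials with the leading coefficient and the discriminant of $p$ with respect to $z_i$. It is a non-zero polynomial of degree $\leq Cn^{2A}$. Over any ball free of zeros of $\widetilde p$, the zero set of $p$ is the union of at most $n^A$ graphs $z_i=f(z')$ of holomorphic functions, which omit the values $b_1$ and $b_2$.

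Choose an integer $q$ and $\beta\in(0,1/2)$ so that
\[ \alpha_*q/2\geq3K+3~,\qquad\beta(3K+3+\alpha_*)\leq\epsilon~, \]
and let $\ell=\lfloor\beta n\rfloor$, $R=e^{-\alpha_*\ell/2}$. Write $\eta=g\eta'$, where $g=\Phi_{(n-\ell,n]}$ and $\eta'=\Phi_{n-\ell}\xi$ are independent, and set $y=g\xi$. Outside a rare event, we have:
\begin{enumerate}
\item[(i)] $\dist(\eta,y)\leq R^2$, by (\ref{eq:contr});
\item[(ii)] $L_j(g,\xi)\geq L_j(g)-\ell/(2qr)$, and $L_j(g^{-1},\cdot)$ is $e^{2K\ell}$-Lipschitz, for all $j$;
\item[(iii)] if $\eta\in\F'$, then $\widetilde p$ has no zeros within $2R$ of $x'(\eta)$, by the induction hypothesis.
\end{enumerate}
Thus it suffices to consider those $g$ for which (ii) holds, $y$ is within $R^2$ of $\F'$, and the complex ball $\mathcal B$ of radius $R$ about $x'(y)$ is free of zeros of $\widetilde p$. Condition on such a $g$. For each branch $f$ over $\mathcal B$, let $Q_f$ be its Taylor polynomial of degree $q-1$ at $x'(y)$, and write
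\[ P_f(\zeta)=x_i(\zeta)-Q_f(x'(\zeta))=\langle\phi_f,w(\zeta)\rangle~. \]

We first bound $P_f(\eta)$ from below. Let $y'$ be the point of the chart obtained from $y$ by adding $e^{-3K\ell}$ to the $i$-th coordinate. Then $P_f(y')-P_f(y)=e^{-3K\ell}$, so $|P_f(g\zeta)|\geq\frac12e^{-3K\ell}$ for one of the two flags $\zeta=\xi$, $\zeta=g^{-1}y'$. As $L_j(g,\zeta)=-L_j(g^{-1},g\zeta)$, it follows from (ii) and (\ref{eq:rho}) that both flags satisfy $\|\rho(g)w(\zeta)\|\geq c_qe^{-\ell}\|\rho(g)\|$. The identity
\begin{equation}\label{eq:Pf}
P_f(g\zeta)=\frac{\langle\rho(g)^\T\phi_f,w(\zeta)\rangle}{\|\rho(g)w(\zeta)\|}
\end{equation}
now yields $\|\rho(g)^\T\phi_f\|\geq\frac12c_qe^{-(3K+1)\ell}\|\rho(g)\|$. Apply (\ref{eq:Pf}) with $\zeta=\eta'$, and Claim~\ref{cl:bounded} with $\phi=\rho(g)^\T\phi_f$. Outside a rare event, we get for all the branches
\begin{equation}\label{eq:Plow}
|P_f(\eta)|\geq\tfrac12c_q\,e^{-(3K+2)\ell}~.
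\end{equation}

On the other hand, suppose that (i) holds and $(x'(\eta),x_i(\eta))$ is within $e^{-\epsilon n}\leq R^2$ of a zero $(z',z_i)$ of $p$. Then $|z'-x'(y)|\leq2R^2$, and $z_i=f(z')$ for some branch $f$, with $|f(z')|\leq2$. By Schottky's theorem, a holomorphic function in a disc which omits $b_1$ and $b_2$ is bounded on a smaller concentric disc in terms of its value at the centre. Applying it on complex lines through $z'$, we get $|f|\leq C$ on the ball of radius $R/2$ about $x'(y)$. The Cauchy estimates then give
\[ |P_f(\eta)|\leq|x_i(\eta)-f(x'(\eta))|+|(f-Q_f)(x'(\eta))|\leq Ce^{-\epsilon n}/R+C_qR^q\leq C_q'\,e^{-(3K+3)\ell}~. \]
For large $n$ this is incompatible with (\ref{eq:Plow}).
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{s:1}

By a \emph{system} we mean a set of pairs $(\Lambda,j)$, where $1\leq j\leq r$, and any two of the intervals $\Lambda\subset(0,n]$ are either equal or disjoint. A system is \emph{$\epsilon$-defective at $t$} if $D_j(\Lambda,t)\geq\epsilon n$ for all its pairs. Large negative defects are excluded by (\ref{eq:upper}), and there are polynomially many systems of size $k+1$. Hence Theorem~\ref{thm:1} follows from the case $T=I$, $q=k$ of the following statement.

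\begin{prop}\label{p:main}
Fix an integer $q\geq0$ and $A,\epsilon>0$. Let $T\subset I$ be a semialgebraic set of dimension $\leq q$ and degree $\leq n^A$, and let $\mathcal S$ be a system of size $q+1$. Then the event that $\mathcal S$ is $\epsilon$-defective at some $t\in T$ is rare.
\end{prop}

If $q=0$, the set $T$ consists of polynomially many points, and Lemma~\ref{l:ld} applies. Let $q\geq1$, and assume that the proposition holds in all lower dimensions, for all $A$ and $\epsilon$. Fix $A$. The inductive step consists of a probabilistic estimate for a special configuration of defects, and a deterministic argument showing that such a configuration is always present.

A \emph{configuration} consists of adjacent intervals $(a,m]$ and $B=(m,m+\ell]$ in $(0,n]$, a non-empty set $J$ of indices, and a system $\mathcal S''$ of size $q+1-|J|$ whose intervals are disjoint from $(a,m+\ell]$. We set $\mathcal S'=\mathcal S''\cup\{((a,m],j):j\in J\}$.

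\begin{cl}\label{cl:config}
For any $\theta>0$ there is $\beta_0(\theta)>0$ with the following property. Fix $0<\beta\leq\beta_0(\theta)$ and $\theta'>0$. For any $T$ as above and any configuration with $\ell=\lfloor\beta n\rfloor$, the following event is rare: there exists $t\in T$ at which $\mathcal S'$ is $\theta$-defective and
\begin{equation}\label{eq:grow}
D_j((a,m+\ell],t)-D_j((a,m],t)\geq\theta'n\qquad\text{for all }j\in J~.
\end{equation}
\end{cl}

\begin{proof}
Use Lemma~\ref{l:approx} with accuracy $\theta n/4$. Let $X'$ and $X''$ be the sets of $t\in T$ at which $\widetilde D_j(\Lambda,t)\geq3\theta n/4$ for all the pairs in $\mathcal S'$ and in $\mathcal S''$, respectively. Each of these sets has polynomial degree, contains the points of $T$ where the system is $\theta$-defective, and consists of points where it is $\theta/2$-defective. Abbreviate $\widetilde\zeta=\widetilde\zeta_{(a,m]}$.

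\smallskip\noindent\emph{Confining the parameter.} For each $i$ and all but finitely many $u\in\R$, the slice $T\cap\{t_i=u\}$ has dimension $\leq q-1$. By the induction hypothesis, the event that $X'$ meets this slice is rare. By the Fubini theorem and the Chebyshev inequality, there is $c_1\in(0,1]$, which does not depend on $\beta$ and $\theta'$, such that outside a rare event all the coordinate projections of $X'$ have length $\leq e^{-c_1n}$. Then $X'$ meets polynomially many cells of mesh $e^{-c_1n}$. Denote their marked points by $t_\nu$, and set $\beta_0=c_1/(4K)$.

\smallskip\noindent\emph{The bad set of flags is small.} Let
\[ T(\eta)=\{t\in T\,:\,\eta\in Z_J(\widetilde\zeta(t))\}~,\qquad E=\{\eta\in\F\,:\,T(\eta)\cap X''\neq\varnothing\}~. \]
These sets have polynomial degree. By Lemma~\ref{l:schub}, the set $\{(t,\eta):t\in T(\eta)\}$ has dimension at most $q+N-|J|$. Therefore $\dim T(\eta)\leq q-|J|$ for almost every $\eta$. If $|J|=q+1$, this means that $\mes E=0$. Otherwise, condition on the matrices in $(a,m]$. This determines the sets $T(\eta)$, and does not affect the matrices involved in $\mathcal S''$. Since $\mathcal S''$ has size $q-|J|+1$, the induction hypothesis applies to $T(\eta)$ and $\mathcal S''$, and the event $\{\eta\in E\}$ is rare for almost every $\eta$. Integrating in $\eta$, we conclude that $\mes E\leq e^{-c_2n}$ outside a rare event, for some $c_2>0$.

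\smallskip\noindent\emph{Using the block $B$.} The set $E$ and the collection $\{t_\nu\}$ are independent of $(g_i)_{i\in B}$; condition on them. Let $\eta^\nu=\Phi_B(t_\nu)^\T\xi$. By Lemma~\ref{l:ld}, outside a rare event
\[ L_j(\Phi_B(t_\nu)^\T,\xi)\geq\ell\,\Gamma_j(t_\nu)-\theta'n/4\qquad\text{for all $\nu$ and $j$.} \]
Suppose that $t$ is as in the claim. Then $t\in X'\subset X''$, and $t$ lies in the cell of some $t_\nu$. The left-hand side of (\ref{eq:grow}) equals $\ell\,\Gamma_j(t)-L_j(\Phi_B(t),\Phi_{(a,m]}(t)\xi)$. Since $e^{2K\ell}e^{-c_1n}\to0$, the bound (\ref{eq:elem}) and the continuity of $\Gamma_j$ give
\[ L_j(\Phi_B(t_\nu),\widetilde\zeta(t))\leq\ell\,\Gamma_j(t_\nu)-3\theta'n/4\qquad(j\in J)~. \]
Consequently, for $j\in J$,
\begin{equation}\label{eq:pair}
|\langle\eta^\nu_j,\widetilde\zeta(t)_j\rangle|=\frac{|\langle\xi_j,\Phi_B(t_\nu)^{\wedge j}\,\widetilde\zeta(t)_j\rangle|}{\|(\Phi_B(t_\nu)^\T)^{\wedge j}\,\xi_j\|}\leq e^{-\theta'n/2}~.
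\end{equation}
As $Z_J(\widetilde\zeta(t))\subset E$, Lemma~\ref{l:schub} yields $\dist(\eta^\nu,E)\leq Ce^{-c\theta'n}$. By Proposition~\ref{p:trans}(b), this event is rare for each of the polynomially many $\nu$.
\end{proof}

\paragraph{Finding the configuration} Consider the following countable list of rare events: the failure of (\ref{eq:elem}) or (\ref{eq:upper}) with a rational $\epsilon$; and, for rational $\theta$, $\beta\leq\beta_0(\theta)$ and $\theta'$, the union over all configurations of the events in Claim~\ref{cl:config}. For each $i$, the union of the first $i$ events in the list has probability at most $e^{-c_i'n}$ for large $n$, uniformly in $T$.

Suppose that Proposition~\ref{p:main} fails for some $\epsilon$. Then for each $i$ we can find $n\geq i$, a set $T$, a system $\mathcal S$, a realisation outside the first $i$ events in the list, and a point $t\in T$ at which $\mathcal S$ is $\epsilon$-defective. We suppress the index $i$, and take all limits as $i\to\infty$. Thus (\ref{eq:elem}) and (\ref{eq:upper}) hold with $o(n)$ in place of $\epsilon n$.

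Pick an interval $(a,b]$ of $\mathcal S$, and let $J_0$ be the set of indices paired with it. Passing to a subsequence, we may assume that $J_0$ is constant and $(b-a)/n\to\bar x$. By (\ref{eq:elem}) and (\ref{eq:upper}), for $a\leq m\leq m'\leq b$
\begin{equation}\label{eq:mono}
-o(n)\leq D_j((a,m'],t)-D_j((a,m],t)\leq2K(m'-m)+o(n)~.
\end{equation}
Hence, along a further subsequence, the limits
\[ f_j(x)=\lim\frac1nD_j\big((a,\min(b,a+\lfloor xn\rfloor)],t\big)~,\qquad0\leq x\leq\bar x~,\quad j\in J_0~, \]
exist. These functions are continuous and non-decreasing, with $f_j(0)=0$ and $f_j(\bar x)\geq\epsilon$.

Let $x_*>0$ be the first point at which one of these functions, say $f_{j_0}$, reaches its maximum. For $0<y<f_{j_0}(x_*)$, consider the last point at which $f_{j_0}$ equals $y$. This gives uncountably many points of $(0,x_*)$. Choose one of them, $x$, which is not the last zero of any $f_j$, and set
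\[ J=\{j\in J_0\,:\,f_j(x')>f_j(x)\text{ for all }x'>x\}~. \]
Then $j_0\in J$, and $f_j(x)>0$ for all $j\in J$. Choose $h>0$ so that $x+2h<x_*$ and the functions $f_j$, $j\in J_0\setminus J$, are constant on $[x,x+2h]$. Denote by $m$, $m'$, $m''$ the integer parts of $a+xn$, $a+(x+h)n$, $a+(x+2h)n$.

We claim that
\begin{equation}\label{eq:later}
\liminf\frac1nD_j((m',b],t)>0\qquad(j\in J_0\setminus J)~.
\end{equation}
Let $P=\Phi_{(m',m'']}(t)^{\wedge j}$, $Q=\Phi_{(m'',b]}(t)^{\wedge j}$ and $w=(\Phi_{(a,m']}(t)\xi)_j$. Since $f_j$ is constant on $[x+h,x+2h]$, both $\|Pw\|$ and $\|P\|$ equal $e^{hn\Gamma_j(t)+o(n)}$. By (\ref{eq:gap}), $s_2(P)\leq e^{hn(\Gamma_j(t)-\alpha_j(t))+o(n)}$. If (\ref{eq:later}) fails, then $\|QP\|\geq e^{(b-m')\Gamma_j(t)-o(n)}$ along a subsequence, and (\ref{eq:three}) gives
\[ \|QPw\|\geq\frac{\|QP\|\,\|Pw\|}{\|P\|}-3\|Q\|\,s_2(P)\geq e^{(b-m')\Gamma_j(t)-o(n)}~. \]
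This means that $f_j(\bar x)=f_j(x+h)$, which is impossible since $x+h<x_*$. Thus (\ref{eq:later}) holds.

Let $\mathcal S''$ consist of the pairs $((m',b],j)$, $j\in J_0\setminus J$, and of all the pairs of $\mathcal S$ with intervals other than $(a,b]$. Its size is $q+1-|J|$. For some rational $\theta>0$, the system $\mathcal S'=\mathcal S''\cup\{((a,m],j):j\in J\}$ is eventually $\theta$-defective at $t$. Next choose a rational $\beta<\min(h,\beta_0(\theta))$, and then a positive rational $\theta'<\min_{j\in J}(f_j(x+\beta)-f_j(x))$. With $\ell=\lfloor\beta n\rfloor$ we obtain a configuration for which (\ref{eq:grow}) eventually holds. So one fixed event in the list occurs for all large $i$, contrary to the construction. Proposition~\ref{p:main} and Theorem~\ref{thm:1} are proved.\qed

\begin{proof}[Proof of Corollary~\ref{cor:1}]
Item (a) follows from (\ref{eq:upper}), Theorem~\ref{thm:1} and the inequality $n\delta_j(n,t)\leq D_j((0,n],t)$. For (b), there is $j\leq k+1$ with $\delta_j(n,t)=o(1)$, while $j\log\|\Phi_n\|\geq L_j(\Phi_n)$ and $\Gamma_j/j\geq\Gamma_{k+1}/(k+1)$. For (c), suppose that all the defects but $\delta_j$ are $o(1)$. Then
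\[ \tfrac1n\log s_j(\Phi_n)=\gamma_j-\delta_j+o(1)~,\qquad\tfrac1n\log s_{j+1}(\Phi_n)=\gamma_{j+1}+\delta_j+o(1)~, \]
and $s_j\geq s_{j+1}$ forces $\delta_j\leq\frac12\alpha_j+o(1)$. This implies (\ref{eq:half}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2}]
Let $F_0=\R^W\oplus0$ be the Lagrangian subspace of initial data, and take $\xi$ with $\xi_W=F_0$. Write $\Phi=\Phi_n(t)$. Let $s_1'\geq\cdots\geq s_W'$ be the singular values of $\Phi|_{F_0}$, so that $\Phi w_i=s_i'w_i'$ for orthonormal bases $w_i$ of $F_0$ and $w_i'$ of $\Phi F_0$. Let $\mathsf J$ be the matrix of the symplectic form. The vector $\mathsf Jw_W$ is orthogonal to $F_0$, the vector $\mathsf Jw_W'$ is orthogonal to $\Phi F_0$, and
\[ \langle\mathsf Jw_W',\Phi\mathsf Jw_W\rangle=\langle\mathsf J\Phi w_W,\Phi\mathsf Jw_W\rangle/s_W'=1/s_W'~. \]
Applying $\Phi^{\wedge(j+1)}$ to the unit vector $w_1\wedge\cdots\wedge w_j\wedge\mathsf Jw_W$, we obtain
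\[ e^{L_{j+1}(\Phi)}\geq s_1'\cdots s_j'/s_W'\geq e^{L_j(\Phi,\xi)}/s_W'\qquad(0\leq j\leq W)~, \]
where $L_0=0$. By Theorem~\ref{thm:1} with $k=p+1$, one of the $k+1$ indices $W-p-1\leq j\leq W$ satisfies $L_j(\Phi,\xi)\geq n\Gamma_j(t)-o(n)$. Together with (\ref{eq:upper}), this gives
\[ s_W'\geq e^{-n\gamma_{j+1}(t)-o(n)}\geq e^{-n\gamma_{W-p}(t)-o(n)} \]
uniformly in $t$. It remains to note that $\|\psi(n)\|+\|\psi(n-1)\|\geq s_W'\|\psi(0)\|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:2}}\label{s:2}

For a relatively open interval $U\subset I$, the quantity $\limsup_n\sup_{t\in U}\delta_j(n,t)$ is measurable with respect to the tail $\sigma$-algebra. So it is almost surely a constant, which is non-negative by (\ref{eq:upper}). Let $\Sigma_j$ be the set of points such that this constant is positive for every interval $U$ containing the point. It is closed, and (a) holds by a covering argument.

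To prove (b), fix $j$ and an interval $U$ meeting $\Sigma_j$; countably many intervals suffice. The upper bound is contained in Corollary~\ref{cor:1}. There is $\epsilon>0$ such that almost surely, for infinitely many $n$,
\begin{equation}\label{eq:seed}
\delta_j(n,t)\geq\epsilon\qquad\text{for some }t\in U~.
\end{equation}
We shall show that a small change of the parameter turns this partial cancellation into a complete one. Fix a rational $0<\theta<\min(\epsilon/3,\alpha_*)$, and abbreviate $D(m,t)=D_j((0,m],t)$. All the previous estimates are applied in $(0,3n]$ and in their almost sure form, with errors $o(n)$.

\paragraph{The set-up} For $m_0\leq n$, use Lemma~\ref{l:approx} with accuracy $\theta n/4$ to define
\[ X(m_0)=\{t\in U\,:\,\theta n/2\leq\widetilde D_j((0,m_0],t)\leq5\theta n/2\}~. \]
On this set $\theta n/4\leq D(m_0,t)\leq3\theta n$. By Lemma~\ref{l:ld} and the Fubini theorem, there is $c_1=c_1(\theta)\in(0,1]$ such that, outside a rare event, $X(m_0)$ has length $\leq e^{-c_1n}$. It is then divided by the grid of mesh $e^{-c_1n}$ into polynomially many pieces $Y$; denote by $t_Y$ the marked point of the cell of $Y$. Set
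\[ \beta=\min(\theta,c_1)/(8K)~,\qquad\ell=\lfloor\beta n\rfloor~,\qquad\theta'=\beta\theta/4~. \]
Since $k=1$ and the interval $(0,m_0]$ already carries a defect, Theorem~\ref{thm:1} shows that
\begin{equation}\label{eq:regular}
L_j(\Phi_\Lambda(t),\xi)\,,\ L_j(\Phi_\Lambda(t))=|\Lambda|\Gamma_j(t)+o(n)\qquad\big(t\in X(m_0)~,\ \Lambda\subset(m_0,3n]\big)~.
\end{equation}
Say that a piece $Y$ is \emph{active at $m$} if $D(m+\ell,t)-D(m,t)\geq\theta'n$ for some $t\in Y$.

\begin{cl}\label{cl:start}
If $n$ is large and (\ref{eq:seed}) holds, then there is $m_0\in[\epsilon n/(3K),n]$ such that some piece of $X(m_0)$ is active at $m_0$, and $m_0$ is divisible by $\ell$.
\end{cl}

\begin{proof}
Take $t$ from (\ref{eq:seed}), so that $D(n,t)\geq\epsilon n$. Follow $D(m,t)$ along the multiples of $\ell$. As in (\ref{eq:mono}), this sequence is non-decreasing up to $o(n)$, and each step increases it by at most $\theta n/2$. Between the first time it reaches $\theta n$ and the first time it reaches $2\theta n$ it gains at least $\theta n/2$, in at most $2/\beta$ steps. One of these steps, starting at some $m_0\leq n$, gains at least $\theta'n$. We have $\theta n-o(n)\leq D(m_0,t)<2\theta n$, so $t\in X(m_0)$. Finally, (\ref{eq:elem}) and (\ref{eq:regular}) give
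\[ L_j(\Phi_n(t))\geq L_j(\Phi_n(t),\Phi_{m_0}(t)^{-1}\xi)\geq(n-m_0)\Gamma_j(t)-Km_0-o(n)~, \]
whence $\epsilon n\leq2Km_0+o(n)$.
\end{proof}

\begin{cl}\label{cl:prop}
Almost surely, the following holds for large $n$ and all $m_0\leq n$, $m_0\leq m\leq2n$. A piece $Y$ of $X(m_0)$ which is active at $m$ is also active at $m+\ell$.
\end{cl}

\begin{proof}
Let $B=(m,m+\ell]$, $B'=(m+\ell,m+2\ell]$, $\widetilde\zeta=\widetilde\zeta_{(0,m]}$, and
\[ E=\bigcup_{t\in Y}Z_{\{j\}}(\widetilde\zeta(t))~,\qquad\eta=\Phi_B(t_Y)^\T\xi~,\qquad\eta'=\Phi_{B\cup B'}(t_Y)^\T\xi~. \]
The set $E$ has polynomial degree, and both $E$ and $t_Y$ are determined by $g_1,\cdots,g_m$. There are polynomially many triples $(m_0,Y,m)$. So we may assume that, for all of them, the estimates of Lemma~\ref{l:ld} hold at $t_Y$ for the blocks $B$, $B'$ and the flag $\xi$, with errors $o(n)$. By (\ref{eq:contr}) and Proposition~\ref{p:trans}(a), we may also assume that
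\[ \dist(\eta,\eta')\leq e^{-\alpha_*\ell}~,\qquad\dist(\eta',\partial E)\geq e^{-o(n)}~. \]

Suppose $Y$ is active at $m$. Exactly as in (\ref{eq:pair}), $\eta$ is exponentially close to $E$, and hence so is $\eta'$. Since $\eta'$ is far from $\partial E$, it lies in $E$. In other words, there is $t'\in Y$ for which
\[ \langle\xi_j,Pw\rangle=0~,\qquad\text{where}\quad P=\Phi_{B'}(t_Y)^{\wedge j}~,\quad w=(\Phi_B(t_Y)\widetilde\zeta(t'))_j~. \]
By (\ref{eq:three}), $\|P^\T\xi_j\|\,\|Pw\|\leq3\|P\|\,s_2(P)$. Hence, by (\ref{eq:gap}),
\[ L_j(\Phi_{B\cup B'}(t_Y),\widetilde\zeta(t'))-L_j(\Phi_B(t_Y),\widetilde\zeta(t'))=\log\|Pw\|\leq\ell\,(\Gamma_j(t_Y)-\alpha_j(t_Y))+o(n)~. \]
By (\ref{eq:elem}) and the choice of $\beta$, replacing $t_Y$ with $t'$ and $\widetilde\zeta(t')$ with $\Phi_m(t')\xi$ changes the left-hand side by $o(1)$. Therefore $D(m+2\ell,t')-D(m+\ell,t')\geq\ell\alpha_j(t')-o(n)\geq\theta'n$.
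\end{proof}

\paragraph{Complete cancellation} By the two claims, for infinitely many $n$ there are $m_0\geq\epsilon n/(3K)$ and a piece of $X(m_0)$ which is active at $2m_0$. Let $t'$ be a point of this piece at which the defining inequality holds. Evaluating everything at $t'$, set
\[ Z=\Phi_{m_0}^{\wedge j}~,\quad P=\Phi_{(m_0,2m_0]}^{\wedge j}~,\quad Q=\Phi_{(2m_0,2m_0+\ell]}^{\wedge j}~,\quad w=Z\xi_j/\|Z\xi_j\|~. \]
Then $\|QPw\|\leq e^{\ell\Gamma_j-\theta'n}\|Pw\|$, whereas $\|QP\|/\|P\|=e^{\ell\Gamma_j+o(n)}$ by (\ref{eq:regular}). Thus (\ref{eq:three}) and (\ref{eq:gap}) imply
\[ \|Pw\|\leq e^{o(n)}s_2(P)\leq e^{m_0(\Gamma_j-\alpha_j)+o(n)}~. \]
Next, $D(m_0,t')\leq3\theta n$ gives $\|Z\|/\|Z\xi_j\|\leq e^{3\theta n+o(n)}$ and $s_2(Z)\leq e^{m_0(\Gamma_j-\alpha_j)+3\theta n+o(n)}$. One more application of (\ref{eq:three}) yields
\[ \|PZ\|\leq\frac{\|Z\|}{\|Z\xi_j\|}\Big(\|Pw\|\,\|Z\xi_j\|+3\|P\|\,s_2(Z)\Big)\leq e^{2m_0\Gamma_j-m_0\alpha_j+6\theta n+o(n)}~. \]
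Hence $\delta_j(2m_0,t')\geq\frac12\alpha_j(t')-9K\theta/\epsilon-o(1)$. As $\theta$ is arbitrarily small, (b) follows.

\paragraph{Generic parameters} By (b), for any $n_0$ and $\epsilon>0$ the open set
\[ \{t\,:\,\delta_j(n,t)>\tfrac12\alpha_j(t)-\epsilon\ \text{ for some }n\geq n_0\} \]
is dense in the interior of $\Sigma_j$. Therefore $\limsup_n\delta_j(n,t)=\frac12\alpha_j(t)$ on a residual subset of this interior. The set of $t$ for which $0$ is a limit point of the vector $(\delta_j(n,t))_{j\leq r}$ is a $G_\delta$ which almost surely contains the rational points, so it is also residual. The boundaries of the $\Sigma_j$ are nowhere dense, and can be discarded.

By Corollary~\ref{cor:1} and (a), the set of limit points is contained in the union of segments appearing in (c). For a generic $t$ it contains the endpoints of all these segments. It is connected, since the sequence is bounded and its increments tend to zero by (\ref{eq:elem}). This proves (c), and completes the proof of the theorem.\qed

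\section{Proof of Theorem~\ref{thm:3}}\label{s:3}

We use the following consequence of Theorem~\ref{thm:2}(a) and stationarity. If a compact interval $U$ is disjoint from $\Sigma_j$, then for any intervals $\Lambda$ of length tending to infinity
\begin{equation}\label{eq:inprob}
\sup_{\lambda\in U}\Big|\frac1{|\Lambda|}L_j(\Phi_\Lambda(\lambda))-\Gamma_j(\lambda)\Big|\to0\qquad\text{in probability.}
\end{equation}
The same applies to the upper bound (\ref{eq:upper}), and hence (\ref{eq:gap}) is available for these intervals.

\paragraph{The spectrum} Let $U$ be a compact interval disjoint from $\Sigma_W$. Set $Z=\Phi_{(-n,0]}(\lambda)$ and $X=\Phi_n(\lambda)$. Along a subsequence, (\ref{eq:inprob}) and (\ref{eq:upper}) hold almost surely for $Z$, $X$ and $XZ$. Suppose that for some $\lambda\in U$ the equation on $\Z$ has a polynomially bounded solution, with unit initial data $w\in\R^{2W}$. Then $\|Z^{-1}w\|,\|Xw\|\leq n^C$. We have $s_{W+1}(Z)=1/s_W(Z)\leq e^{-n\gamma_W+o(n)}$, so $w$ is within $e^{-n\gamma_W+o(n)}$ of the span of the first $W$ left singular vectors of $Z$. The unit $W$-vector $a$ representing this span is therefore within $e^{-n\gamma_W+o(n)}$ of a vector $w\wedge a'$ with $\|a'\|=1$. Consequently,
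\[ \|X^{\wedge W}a\|\leq n^C\|X^{\wedge(W-1)}\|+e^{-n\gamma_W+o(n)}\|X^{\wedge W}\|\leq e^{n(\Gamma_W-\gamma_W)+o(n)}~, \]
\[ \|(XZ)^{\wedge W}\|\leq\|X^{\wedge W}a\|\,\|Z^{\wedge W}\|+\|X^{\wedge W}\|\,s_2(Z^{\wedge W})\leq e^{n(2\Gamma_W-\gamma_W)+o(n)}~. \]
This contradicts (\ref{eq:inprob}) for $XZ$. By Schnol's theorem, the energies with a polynomially bounded solution are dense in the spectrum. So the interior of $U$ is disjoint from $\sigma$, and $\sigma\subset\Sigma_W$.

Conversely, let $U$ be a compact interval disjoint from $\sigma$. For $\lambda\in U$, the initial data of the solutions that are square summable at $-\infty$ form a Lagrangian subspace $F^-(\lambda)$. It is spanned by columns of the resolvent of the operator on $\Z$, restricted to two adjacent sites, and so depends continuously on $\lambda$. It is covariant under the shift, and for fixed $\lambda$ it almost surely coincides with the Oseledets subspace of the positive exponents. Thus $\log\|\Phi_n(\lambda)^{\wedge W}F^-(\lambda)\|$ is an ergodic sum of an integrable random element of $C(U)$, with mean $\Gamma_W$. This sum is a lower bound for $L_W(\Phi_n(\lambda))$. The ergodic theorem in $C(U)$ and (\ref{eq:upper}) show that $\delta_W(n,\cdot)\to0$ uniformly on $U$. This proves (a).

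\paragraph{The intermediate exponents} Suppose that (b) fails for some $j$. Then there are $v_0\in\supp v$ and a non-degenerate compact interval $U$, disjoint from $\Sigma_j$, on which $|\lambda-v_0|<2-2\cos\frac\pi{W+1}$.

\begin{cl}\label{cl:dense}
There exist $\lambda_-,\lambda_+\in U$ such that the closed semigroup $S\subset G\times G$ generated by the support of $(g_1(\lambda_-),g_1(\lambda_+))$ contains $\{\mathbbm1\}\times G$.
\end{cl}

\begin{proof}
Let $g^0(\lambda)$ be the transfer matrix for $V=\Delta_W+v_0$. The eigenvalues of $\Delta_W$ are $\mu_i=2\cos\frac{\pi i}{W+1}$. Hence $g^0(\lambda)$ is conjugate in $G$ to the direct sum of $W$ planar rotations, by the angles $\varphi_i(\lambda)=\arccos\frac{\lambda-v_0-\mu_i}2$. The derivatives $\varphi_i'$ have distinct branch points, and are therefore linearly independent. So we can choose $\lambda_\pm$ for which $\pi$ and the $2W$ numbers $\varphi_i(\lambda_\pm)$ are rationally independent. By Kronecker's theorem, $S$ contains a product $\mathbb T_-\times\mathbb T_+$ of two compact tori, with $g^0(\lambda_\pm)\in\mathbb T_\pm$. Each torus contains a conjugate of the circle $\{e^{\varphi\mathsf J}\}$.

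Replacing one diagonal entry $v_0$ with another point of $\supp v$ multiplies the transfer matrix on the left by a symplectic transvection $\tau$, which does not depend on $\lambda$. Thus $(\tau,\tau)\in S$. Any transvection has the form $x\mapsto x+b\langle\mathsf Jw,x\rangle w$ with $\|w\|=1$ and $b\neq0$. Its product with $e^{\varphi\mathsf J}$ is a rotation on the orthogonal complement of $\operatorname{span}(w,\mathsf Jw)$, and has trace $2\cos\varphi+b\sin\varphi$ on this plane. For small $\varphi$ of the appropriate sign the trace lies in $(-2,2)$, so the powers of the product are bounded. It follows that there are $h_\pm\in\mathbb T_\pm$ for which $(h_-\tau,h_+\tau)$ has bounded powers. The inverse of such an element is a limit of its positive powers, whence $(\tau,\tau)^{-1}\in S$.

Each generator of $S$ is a product of $(g^0(\lambda_-),g^0(\lambda_+))$ and elements $(\tau,\tau)$. Therefore $S$ is a closed group. The Lie algebra of $\{g:(\mathbbm1,g)\in S\}$ is non-zero, and is normalised by the second projection of $S$, which is Zariski dense. Since $G$ is connected with simple Lie algebra, the claim follows.
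\end{proof}

Let $\Phi$ and $\Phi'$ be independent copies of $\Phi_n$. Denote by $a(\lambda)$ the top left singular vector of $\Phi(\lambda)^{\wedge j}$, and by $b(\lambda)$ the top right singular vector of $\Phi'(\lambda)^{\wedge j}$. Fix an integer $p$, and let $h$ be a copy of $\Phi_p$ independent of $\Phi$ and $\Phi'$. Consider
\[ \chi(\lambda)=\langle b(\lambda),h(\lambda)^{\wedge j}a(\lambda)\rangle\,\langle b(\lambda),a(\lambda)\rangle~, \]
which does not depend on the signs of $a$ and $b$. By (\ref{eq:inprob}) and (\ref{eq:gap}), with probability tending to one the top singular values are simple throughout $U$, so $\chi$ is continuous on $U$. If the first factor of $\chi$ vanishes at $\lambda$, then
\[ \|(\Phi'h\Phi)^{\wedge j}\|\leq\|h^{\wedge j}\|\big(\|\Phi'^{\wedge j}\|\,s_2(\Phi^{\wedge j})+s_2(\Phi'^{\wedge j})\,\|\Phi^{\wedge j}\|\big)\leq e^{n(2\Gamma_j-\alpha_j)+o(n)}~. \]
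The same applies to the second factor, with $h$ omitted. In view of (\ref{eq:inprob}) for products of length $2n+p$ and $2n$, the probability that $\chi$ has a zero in $U$ tends to zero. Hence, for every $p$,
\begin{equation}\label{eq:nosign}
\mathbb P\{\chi(\lambda_-)>0>\chi(\lambda_+)\}\to0\qquad(n\to\infty)~.
\end{equation}

On the other hand, pass to a subsequence along which the four directions $a(\lambda_\pm)$, $b(\lambda_\pm)$ converge jointly in distribution, to $a_\pm$, $b_\pm$. The limits represent isotropic $j$-planes, and the $a_\pm$ are independent of the $b_\pm$. The law of each $a_\pm$ is the Furstenberg measure, which gives zero mass to hyperplanes in the span of the isotropic $j$-vectors \cite[Sections III.2--III.3]{BL}. Thus $\langle b_\pm,a_\pm\rangle\neq0$ almost surely. For each value of $a_+$ there is $g\in G_c$ with $g^{\wedge j}a_+=-a_+$, because $G_c$ is transitive on orthonormal isotropic frames. So the set of $g\in G_c$ satisfying
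\[ \langle b_+,g^{\wedge j}a_+\rangle\,\langle b_+,a_+\rangle<0 \]
is almost surely open and non-empty. By separability, some deterministic $g$ satisfies this inequality with positive probability. Since also $\langle b_-,a_-\rangle^2>0$, there are $c>0$ and a neighbourhood $\mathcal N$ of $(\mathbbm1,g)$ such that, for large $n$ in the subsequence,
\[ \mathbb P\{\chi(\lambda_-)>0>\chi(\lambda_+)\}\geq c\ \mathbb P\{(h(\lambda_-),h(\lambda_+))\in\mathcal N\}~. \]
Here $c$ and $\mathcal N$ do not depend on $p$. By Claim~\ref{cl:dense}, the right-hand side is positive for a suitable $p$. This contradicts (\ref{eq:nosign}), and the theorem is proved.\qed

\begin{thebibliography}{99}
\small
\bibitem{BPR} S.~Basu, R.~Pollack, M.-F.~Roy, Algorithms in real algebraic geometry, 2nd ed., Springer, 2006.
\bibitem{BQ} Y.~Benoist, J.-F.~Quint, Random walks on reductive groups, Springer, 2016.
\bibitem{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, Real algebraic geometry, Springer, 1998.
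\bibitem{BL} P.~Bougerol, J.~Lacroix, Products of random matrices with applications to Schr\"odinger operators, Birkh\"auser, 1985.
\bibitem{B} J.~Bourgain, Green's function estimates for lattice Schr\"odinger operators and applications, Princeton University Press, 2005.
\bibitem{CS} W.~Craig, B.~Simon, Subharmonicity of the Lyaponov index, Duke Math.\ J.\ 50 (1983).
\bibitem{DD} B.~Deroin, R.~Dujardin, Random walks, Kleinian groups, and bifurcation currents, Invent.\ Math.\ 190 (2012).
\bibitem{FK} H.~Furstenberg, H.~Kesten, Products of random matrices, Ann.\ Math.\ Statist.\ 31 (1960).
\bibitem{G80} I.~Goldsheid, Asymptotic properties of the product of random matrices depending on a parameter, in: Multicomponent random systems, Dekker, 1980.
\bibitem{G95} I.~Goldsheid, Zariski closure of subgroups of the symplectic group and Lyapunov exponents of the Schr\"odinger operator on the strip, Comm.\ Math.\ Phys.\ 174 (1995).
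\bibitem{GM} I.~Goldsheid, G.~Margulis, Lyapunov indices of a product of random matrices, Russian Math.\ Surveys 44 (1989).
\bibitem{GS} I.~Goldsheid, S.~Sodin, Lower bounds on Anderson-localised eigenfunctions on a strip, Comm.\ Math.\ Phys.\ 392 (2022), 125--144; arXiv:2012.03017.
\bibitem{GSch} M.~Goldstein, W.~Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann.\ of Math.\ 154 (2001).
\bibitem{GorKl} A.~Gorodetski, V.~Kleptsyn, Parametric Furstenberg theorem on random products of $\SL(2,\R)$ matrices, Adv.\ Math.\ 378 (2021); arXiv:1809.00416.
\bibitem{Gu} Y.~Guivarc'h, Produits de matrices al\'eatoires et applications aux propri\'et\'es g\'eom\'etriques des sous-groupes du groupe lin\'eaire, Ergodic Theory Dynam.\ Systems 10 (1990).
\bibitem{GR} Y.~Guivarc'h, A.~Raugi, Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence, Z.\ Wahrsch.\ Verw.\ Gebiete 69 (1985).
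\bibitem{Kl} S.~Kleiman, The transversality of a general translate, Compositio Math.\ 28 (1974).
\bibitem{KLS} A.~Klein, J.~Lacroix, A.~Speis, Localization for the Anderson model on a strip with singular potentials, J.\ Funct.\ Anal.\ 94 (1990).
\bibitem{MS} D.~Macera, S.~Sodin, Anderson localisation for quasi-one-dimensional random operators, arXiv:2110.00097.
\bibitem{MB} F.~Martin-Baillon, Lyapunov exponents and stability properties of higher rank representations, arXiv:2011.00902.
\end{thebibliography}

\end{document}
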